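\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[Boundary conditions in random Euclidean matching]{Independence of boundary conditions and cost equidistribution in random Euclidean matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study three problems posed on $n$ independent points of $\RR^d$ with law $\mu$, the cost being the $p$-th power of the distance: the transport of the empirical measure to $\mu$, the matching with a second sample, and the tour alternating between two samples. The known upper and lower asymptotic bounds involve two different constants, the lower one coming from a problem in which points may be sent to the boundary of a cube. Barthe and Bordenave conjectured that these constants are equal. We prove this, with an algebraic rate, for all $p>0$ if $d\ge3$ and for $p<d/2$ if $d\le 2$. We deduce the Beardwood-Halton-Hammersley formula for the three problems. It holds for every law with enough moments when $p<d/2$, and for densities bounded above and below on a convex body when $d\ge3$ and $p$ is arbitrary. The proof adapts the screening method for Coulomb systems to a situation where the points cannot be chosen.
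\end{abstract}

\maketitle

\section{Introduction}
Let $X_1,X_2,\dots$ and $Y_1,Y_2,\dots$ be independent points of $\RR^d$ with law $\mu$, and let $f$ be the density of the absolutely continuous part of $\mu$. The random bipartite matching problem asks for the behavior of
$$M_n=\min_{\pi\in\mathfrak S_n}\sum_{i=1}^n|X_i-Y_{\pi(i)}|^p .$$
By analogy with the theorem of Beardwood, Halton and Hammersley \cite{bhh} on the traveling salesman, one expects that
\begin{equation}\label{bhh}
n^{p/d-1}M_n\longrightarrow\beta\int_{\RR^d}f^{1-p/d},
\end{equation}
except in low dimensions, where the fluctuations of the density change the scaling \cite{akt}.

For problems involving a single sample, such limits are proved by cutting space into small cubes, cf. \cite{yukich}. Solving the problem in each cube gives an upper bound. Allowing connections to the boundary of each cube gives a lower bound, and a deterministic surgery shows that the two bounds are close. With two samples this surgery is not available. The points sent to one face of a cube may all belong to the first sample, and those sent to the opposite face to the second. Joining them may then cost as much as the whole matching.

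Formula \eqref{bhh} was stated for $p=1$ and $d\ge 3$ by Dobri\'c and Yukich \cite{dy}; see also \cite{bm} for the uniform law. Barthe and Bordenave \cite{bb} pointed out a gap in the lower bound of \cite{dy} for non-uniform laws. They proved, for $0<p<d/2$ and under a moment condition, that almost surely
\begin{equation}\label{gap}
\beta'\int f^{1-p/d}\le\liminf_{n\to\infty} n^{p/d-1}M_n\le\limsup_{n\to\infty} n^{p/d-1}M_n\le\beta\int f^{1-p/d},
\end{equation}
where $\beta'$ is the constant of the boundary problem, and they conjectured that $\beta'=\beta$. Their theory also covers the alternating tour. Dereich, Scheutzow and Schottstedt \cite{dss} met the same two-constant phenomenon for the Wasserstein distance between $\mu$ and its empirical measure.

For the uniform law on a cube and $d\ge3$, Goldman and Trevisan showed that the limit exists for all $p\ge1$ in the case of matching and transport \cite{gt1}, and for $1\le p<d$ in the case of the tour \cite{gt2}. Further bounds for non-uniform laws are in \cite{gt2,cgpt}. To our knowledge, the gap has been closed only on the line \cite{gt3} and in the logarithmic regime $p=d=2$, where the constants can be computed \cite{ast,agt}.

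Here we prove that $\beta'=\beta$ and establish \eqref{bhh}. The plan comes from the work of Rota Nodari and Serfaty \cite{rns} on two-dimensional Coulomb systems, which builds on \cite{aco,ss}. They show that the minimal energy per unit volume does not depend on the boundary condition, and deduce that the energy of minimizers is equidistributed. We borrow three operations from them. A good boundary is selected by a mean value argument. The configuration is ``screened'', that is, modified at negligible cost so that its boundary data become prescribed. Screened configurations are then reflected and pasted together.

In \cite{rns}, screening is done by placing new points in a thin layer. Our points are given, and we replace this step by a counting argument. The boundary data of an optimal solution take only $e^{o(n)}$ values, so one value has probability $e^{-o(n)}$. By concentration of measure, a typical sample can be made to produce {\it this} value by changing $o(n)$ points, and we show that the change has negligible transport cost. We do not know what the value is, and we do not need to: a reflection combined with the exchange of the two samples turns any boundary data into data that fit them.

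\subsection{The three problems: Definitions}
Throughout the paper we assume that $p>0$ and
\begin{equation}\label{range}
\min(p,1)<d/2,
\end{equation}
and we set $s=\max(p,1)$. We write $Q_L=[0,L]^d$, $|Q|$ for the volume of $Q$, $\1_Q$ for the Lebesgue measure on $Q$, and $\|\nu\|$ for the total variation of a measure. For nonnegative measures of equal mass, let
$$W(\nu,\nu')=\min\Big\{\int|x-y|^p\,d\pi:\ \pi\text{ has marginals }\pi_1=\nu,\ \pi_2=\nu'\Big\}.$$
The function $W$ is jointly convex and $1$-homogeneous, hence subadditive, and $W^{1/s}$ satisfies the triangle inequality.

A configuration $X=(x_1,\dots,x_n)$ is identified with the measure $\sum_i\delta_{x_i}$. Given two configurations $X,Y$, we call the points of $X$ red and those of $Y$ blue. All graphs are multigraphs whose edges join a red point to a blue one, and a double edge counts as a cycle. The cost of a graph is $c(G)=\sum_{xy\in G}|x-y|^p$. The three problems are indexed by $k\in\{0,1,2\}$.

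\begin{defi}
Let $X$ be a configuration of $n$ points.
\begin{itemize}
\item Transport $(k=0)$: $Y$ is a measure of mass $n$, and $F(X,Y)=W(X,Y)$.
\item Matching $(k=1)$: $Y$ is a configuration of $n$ points, and $F(X,Y)$ is the least cost of a perfect matching. By Birkhoff's theorem it equals $W(X,Y)$.
\item Tour $(k=2)$: $Y$ is a configuration of $n$ points, and $F(X,Y)$ is the least cost of a cycle through all the $2n$ points.
\end{itemize}
We set $F=0$ if $n=0$.
\end{defi}

Moving the vertices of an optimal solution shows that
\begin{equation}\label{lip}
F(X,Y)^{1/s}\le F(X',Y')^{1/s}+2W(X,X')^{1/s}+2W(Y,Y')^{1/s}.
\end{equation}
By Minkowski's inequality, this remains true with an expectation inside each power.

An {\it $n$-sample} of $\mu$ consists of $X=(X_1,\dots,X_n)$ together with $Y=(Y_1,\dots,Y_n)$ if $k=1,2$, and with $Y=n\mu$ if $k=0$. Its cost is denoted by $F_n(\mu)$. A {\it Poisson sample} of intensity $t$ in $Q$ consists of a Poisson process $X$ of intensity $t$ together with an independent copy $Y$ if $k=1,2$, and with $Y=t\1_Q$ if $k=0$. The intensity is $1$ unless specified.

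\begin{defi}\label{defD}
Let $Q$ be a cube, and call $d_Q(x)=\mathrm{dist}(x,\partial Q)$ the depth of $x\in Q$. Let $X,Y$ be carried by $Q$, with possibly different masses, and let $\kappa>0$.

If $k=1,2$, a graph is admissible when its degrees are at most $k$ and it has at most one cycle. A vertex $v$ carries $k-\deg v$ defects, and
$$D_\kappa(X,Y;Q)=\min_{G\ \mathrm{admissible}}\Big(c(G)+\kappa\sum_v(k-\deg v)\,d_Q(v)^p\Big).$$
If $k=0$, a plan $\pi$ is admissible when $\pi_1\le X$ and $\pi_2\le Y$. Its defects are the measures $X-\pi_1$ and $Y-\pi_2$, and
$$D_\kappa(X,Y;Q)=\min_{\pi\ \mathrm{admissible}}\Big(\int|x-y|^p\,d\pi+\kappa\int d_Q^{\,p}\,d(X-\pi_1+Y-\pi_2)\Big).$$
The boundary functional is $D=D_\kappa$ with $\kappa=\min(1,2^{p-1})$.
\end{defi}

For $k=1$ this is the boundary functional of \cite{bb}. With this value of $\kappa$ we have $(a+b)^p\ge\kappa(a^p+b^p)$. Restricting a solution to disjoint cubes $Q^j$ therefore gives
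\begin{equation}\label{super}
F(X,Y)\ge\sum_jD(X|_{Q^j},Y|_{Q^j};Q^j).
\end{equation}

\subsection{Main result on the uniform law}
We set
$$a_n=n^{p/d-1}\,\EE F_n(\1_{Q_1}),\qquad b(L)=L^{-d}\,\EE D(X,Y;Q_L),$$
where $(X,Y)$ is a Poisson sample in $Q_L$. We define $a_n^{per}$ like $a_n$, using the distance of the flat torus. By scaling, $na_n$ is the expected cost of a uniform $n$-sample in a cube of volume $n$.

\begin{thm}\label{th1}
Assume \eqref{range} and let $k\in\{0,1,2\}$. There exist $\beta,\gamma,C>0$, depending only on $d,p,k$, such that for all $n\ge1$ and $L\ge1$,
$$|a_n-\beta|+|a_n^{per}-\beta|\le Cn^{-\gamma},\qquad |b(L)-\beta|\le CL^{-\gamma}.$$
\end{thm}

For $k=1$ the limit of $b(L)$ is the constant $\beta'$ of \eqref{gap}, so the conjecture of \cite{bb} follows. The two-sided rate for $a_n$, and the existence of its limit for the tour when $p\ge d$, also appear to be new.

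\subsection{Main results on general laws}
For an open set $O$, let $I(O)=\int_{O\cap\{f>0\}}f^{1-p/d}$. We consider two hypotheses.
\begin{itemize}
\item[(H1)] $p<d/2$, and $\int|x|^q\,d\mu<\infty$ for some $q>dp/(d-p)$.
\item[(H2)] $d\ge3$, and $\mu=f\1_\Omega$, where $\Omega$ is a bi-Lipschitz image of $Q_1$ (for instance a convex body) and $f$ is bounded above and below on $\Omega$ by positive constants.
\end{itemize}

\begin{thm}\label{th2}
Assume \eqref{range}, let $k\in\{0,1,2\}$, and let $\beta$ be as in Theorem \ref{th1}.
\begin{enumerate}
\item For every probability measure $\mu$ on $\RR^d$, almost surely
$$\liminf_{n\to\infty} n^{p/d-1}F_n(\mu)\ge\beta I(\RR^d).$$
\item Under {\rm(H1)} or {\rm(H2)}, $n^{p/d-1}F_n(\mu)\to\beta I(\RR^d)$ in $L^1$.
\item If {\rm(H1)} holds with $q>2dp/(d-2p)$, the convergence is also almost sure.
\end{enumerate}
\end{thm}

No continuity of $f$ is required, and (H1) allows a singular part. For $p>d/2$ some geometric hypothesis is necessary: if $\mu$ is uniform on two distant cubes, then $\EE F_n(\mu)\ge c\sqrt n\gg n^{1-p/d}$.

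We can also say where the cost is spent. Given an optimal graph $G$, let
$$e_n=n^{p/d-1}\sum_{xy\in G}|x-y|^p\,\frac{\delta_x+\delta_y}2.$$
For $k=0$, replace the sum by the integral against an optimal plan.

\begin{cor}\label{cor}
Under {\rm(H1)} or {\rm(H2)}, $e_n$ converges weakly, in probability, to the measure $\beta f^{1-p/d}\1_{\{f>0\}}$.
\end{cor}

\subsection{Open questions and plan of the paper}
The following points are not settled here.
\begin{itemize}
\item Our exponent $\gamma$ is small, and we do not identify the true size of $a_n-\beta$.
\item In \cite{rns}, equidistribution is carried down to the microscopic scale by iteration. Corollary \ref{cor} is only macroscopic. An iteration would require a control of the mean displacement at all intermediate scales.
\item The method does not cover $d=2$, $p\ge1$, where the exponent $\tau$ of Lemma \ref{fluct} vanishes.
\end{itemize}

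Section \ref{sec2} compares $a_n$ with $b(L)$ and contains the screening construction. Theorem \ref{th1} is deduced in Section \ref{sec3}. Section \ref{sec4} treats general laws. The auxiliary estimates are proved in the appendix.

\section{Comparison of the problems with and without boundary}\label{sec2}

The constants $c,C$ depend only on $d$ and $p$, unless other parameters are present in the statement. This section is devoted to the two following inequalities, in which $K$ and $L_0$ are large constants.

\begin{prop}\label{easy}
We have $c\le a_N\le C$ for all $N\ge 1$. If $L\ge L_0$ and $N\ge L^K$, then
$$b(L)\le a_N^{per}+C/L\le a_N+C/L.$$
In particular $b$ is bounded on $[1,\infty)$.
\end{prop}

\begin{prop}[Screening]\label{screen}
There exists $\gamma>0$ such that, if $L\ge L_0$ and $N\ge L^K$, then
$$a_N\le b(L)+CL^{-\gamma}.$$
\end{prop}

\subsection{Preliminary results}
An {\it $r$-grid} of a cube is a product partition into boxes, called cells, with sides in $[r,2r]$. A cube of side at least $r$ has an $r$-grid made of equal cubes. The cells of a grid can be listed so that consecutive ones are adjacent. Given a grid, $\nu^r$ denotes the measure which is uniform in each cell and gives it the same mass as $\nu$.

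For a signed measure $\nu$ of mass zero on a box $Q$, we set $[\nu]_Q=W(\nu_+,\nu_-)$ if $p\le1$, and
$$[\nu]_Q=\inf\Big\{\int_Q|j|^p:\ \int\varphi\,d\nu=\int_Q\nabla\varphi\cdot j\ \text{ for all }\varphi\in C^1(\RR^d)\Big\}\quad\text{if }p>1.$$
For $p\le 1$, Kantorovich-Rubinstein duality shows that $[\cdot]_Q$ is a norm and that $W(\nu,\nu')=[\nu-\nu']_Q$. In both cases $[\cdot]_Q^{1/s}$ is subadditive, and
\begin{equation}\label{paste}
\Big[\sum_i\nu_i\Big]_Q\le\sum_i[\nu_i]_{Q^i}
\end{equation}
when the boxes $Q^i\subset Q$ have disjoint interiors. The next three lemmas are proved in the appendix. The first collects standard fluctuation bounds.

\begin{lem}\label{fluct}
Let $Q$ be a cube with an $r$-grid, $r\ge1$, and let $\Lambda\ge1$. Let $X$ be a finite family of independent points of $Q$, not necessarily with the same law, and let $\lambda=\EE X$.
\begin{enumerate}
\item Assume $p<d/2$ and $\lambda(Q)\le\Lambda|Q|$. If $X'$ is another such family with mean $\lambda$, coupled with $X$ in any way, then
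$$\EE W(X,X')\le Cr^p\,\EE\|X-X'\|+Cr^{p-d/2}|Q|.$$
\item If $\lambda\le\Lambda\1_Q$, then $\EE[X^r-\lambda^r]_Q\le Cr^{-\tau}|Q|$, where $\tau=sd/2-p>0$.
\item If $\Lambda^{-1}\1_Q\le\lambda\le\Lambda\1_Q$, then $\EE W(X,\lambda)\le C|Q|$. Moreover, the points can be put in a cyclic order such that $\EE\sum_i|x_i-x_{i+1}|^p\le C|Q|$.
\end{enumerate}
\end{lem}

The second lemma says that changing few points is cheap, provided that the change creates little flux at large scales. It uses a small fraction of the mass to carry that flux, a device found in \cite{gt1,gt2}.

\begin{lem}\label{stab}
Let $Q$ be a cube with an $r$-grid. Let $X,Z,\lambda$ be nonnegative measures of equal mass on $Q$, with $\lambda\ge\Lambda^{-1}\1_Q$. For $0<\ep\le\ep_0(p)$,
$$W(X,Z)\le C\Big(\ep\,W(X,\lambda)+r^p\|X-Z\|+\ep^{1-s}[X^r-Z^r]_Q\Big).$$
\end{lem}

The third lemma is needed only for the tour.

\begin{lem}\label{merge}
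Let $G$ be a $2$-regular graph with $M$ cycles, and let $x_1,\dots,x_n$ be its red vertices, listed in any order. There exist a cycle $G'$ through all the vertices and a set $S$ of $M-1$ indices such that
$$c(G')^{1/s}\le c(G)^{1/s}+4J^{1/s},\qquad J=\sum_{i\in S}|x_i-x_{i+1}|^p.$$
For $i\in S$, the points $x_i$ and $x_{i+1}$ lie on different cycles of $G$.
\end{lem}

We also use McDiarmid's inequality \cite{mcd}. If a function $g$ of $n$ independent variables changes by at most $a$ when one variable is changed, then $\PP(g-\EE g\ge t)\le e^{-2t^2/(na^2)}$. Apply this to $-d_H(\cdot,\cA)$, where $d_H(\cdot,\cA)$ is the number of coordinates that must be changed to enter a set $\cA$. We get
\begin{equation}\label{blow}
\EE\,d_H(\cdot,\cA)\le\Big(\frac n2\log\frac1{\PP(\cA)}\Big)^{1/2}.
\end{equation}

\subsection{Proof of Proposition \ref{easy}}
Take a uniform $N$-sample in a cube of volume $N$. The bound $a_N\le C$ follows from Lemma \ref{fluct}(3) and \eqref{lip}; for $k=2$ one compares $F(X,Y)$ with $F(X,X)$. The balls of a small radius $c$ around the red points cover at most half of the cube. The expected mass of $Y$ outside these balls is thus at least $N/2$, whence the lower bound on $a_N$.

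The cube contains $\lfloor N^{1/d}/L\rfloor^d$ disjoint open cubes of side $L$. Inequality \eqref{super} holds for these cubes with the torus distance as well, since $L\le N^{1/d}/2$. By the Poisson approximation of the binomial law, the sample restricted to one of them is within $CL^{2d}/N$ of a Poisson sample in total variation. Moreover $D\le CL^p(\|X\|+\|Y\|)$, so $D$ has $L^2$ norm at most $CL^{p+d}$ under both laws. The Cauchy-Schwarz inequality gives
$$Na_N^{per}\ge\lfloor N^{1/d}/L\rfloor^d\big(L^db(L)-CL^{p+2d}N^{-1/2}\big).$$
Since $a_N^{per}\le a_N\le C$, the result follows for $K$ large. \qed

\subsection{Selection of a good boundary}
We fix the scales used in the rest of the section:
$$\sigma=\tfrac18\min(p,1/p),\qquad r=L^{\sigma/(4p)},\qquad w=L^{1-\frac p{2(d+p)}},\qquad\eta=L^{-\gamma_0}.$$
Here $\gamma_0>0$ is chosen so small that
\begin{equation}\label{scales}
L^{-\sigma/4}\le\eta,\qquad r^{-\tau}\le\eta^{2s+1},\qquad w\le\eta^2L.
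\end{equation}
We assume that $L$ is large and write $b=b(L)$.

For $k=1,2$, a defect of depth $a$ will be joined to a defect near its mirror image. Each of the two should therefore pay $\frac12(2a)^p$. Accordingly we set $D^*=D_{2^{p-1}}$ if $k=1,2$, and $D^*=D$ if $k=0$.

\begin{lem}\label{good}
There exists $\ell\in[L/2,L]$ such that a Poisson sample in $Q_\ell$ satisfies
\begin{equation}\label{cheap}
D^*(X,Y;Q_\ell)\le(b+C\eta)\ell^d
\end{equation}
with probability at least $c\eta$.
\end{lem}

\begin{proof}
By Markov's inequality, $D(X,Y;Q_L)\le(b+\eta)L^d$ with probability at least $\eta/(b+\eta)\ge c\eta$. If $k=0$ or $p\le1$, then $D^*=D$ and we take $\ell=L$.

Assume now $k\in\{1,2\}$ and $p>1$. Fix $\theta\in(0,\frac14)$ with $2(\frac12+2\theta)^p<1$. Outside an event of probability $CL^de^{-cw^d}$, every ball of radius $\theta w$ in $Q_L$ contains at least $cw^d$ points of each color. We work on the event where this holds and $D\le(b+\eta)L^d$. It has probability at least $c\eta$. Let $G$ be an optimal graph for $D$.
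\smallskip

\noindent{\bf Step 1.} {\it A vertex of depth at least $w$ has no defect and no edge longer than $w$.}

This is an exchange argument of the kind behind $L^\infty$ bounds in optimal transport, cf. \cite{bjr}. Suppose that $x$, say red, is a counterexample. If $x$ has an edge longer than $w$, let $y$ be its other end. Otherwise $x$ has a defect, and we let $y$ be a nearest point of $\partial Q_L$ and regard the defect as an edge $xy$. In both cases $|x-y|\ge w$. Since the depth is concave, the midpoint of $xy$ has depth at least $w/2$.

At most $CL^dw^{-p}$ vertices have an edge longer than $\theta w$ or a defect deeper than $\theta w$. This number is smaller than $cw^d$, because $w^{d+p}=L^{d+p/2}$. Hence there is a blue vertex $u$ within $\theta w$ of the midpoint which has degree $k$ and whose edges have length at most $\theta w$. In particular $u$ is not adjacent to $x$.

Let $u'$ be a neighbor of $u$. If $u$ and $x$ lie in the same component, we orient it so that $xy$ points from $x$ to $y$, and take for $u'$ the successor of $u$. Replace the edges $xy$ and $uu'$ by $xu$ and $u'y$. When $y\in\partial Q_L$, this means that the defect passes from $x$ to $u'$. Within one component, the operation reverses a segment. Between two components, it does not increase the number of cycles. The new graph is thus admissible. Its cost exceeds the old one by at most
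$$2\big(\tfrac12|x-y|+2\theta w\big)^p-|x-y|^p<0,$$
a contradiction.
\smallskip

\noindent{\bf Step 2.} {\it Mean value argument.}

For $t\in[w,\eta L]$, restrict $G$ to the cube $[t,L-t]^d$. By Step 1, each defect of the restriction comes from an edge $xy$ of length at most $w$ which is cut by the boundary of this cube. Its price in $D^*$ is at most $2^{p-1}|x-y|^p$. Such an edge is cut for a set of $t$ of measure at most $w$. The total price of the defects, averaged over $t$, is therefore at most
$$C\frac w{\eta L}L^d\le C\eta L^d.$$
It is at most twice this bound for half of the values of $t$. By Fubini's theorem, some deterministic $t$ has this property with probability at least $c\eta$. We take $\ell=L-2t$ and note that $L^d\le(1+C\eta)\ell^d$.
\end{proof}

\subsection{Fixing the boundary data}
Let $\ell$ be given by Lemma \ref{good}. We equip $Q_\ell$ with an $r$-grid and a $1$-grid, both made of equal cubes. A configuration $X$ of $n$ points in $Q_\ell$ is called {\it regular} if
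\begin{itemize}
\item[(R1)] $|n-\ell^d|\le\eta^{-1}\ell^{d/2}$;
\item[(R2)] $[X^r-n\ell^{-d}\1_{Q_\ell}]_{Q_\ell}\le\eta^{-2}r^{-\tau}\ell^d$;
\item[(R3)] every point of $Q_\ell$ is within distance $\log^2\ell$ of $X$;
\item[(R4)] at most $4d\,\ell^{d-1/2}$ points of $X$ have depth at most $\sqrt\ell$.
\end{itemize}

\begin{lem}\label{freeze}
There exist integers $n_1,n_2$ and a compact set $\cA\subset Q_\ell^{n_1}\times Q_\ell^{n_2}$ with the following properties. {\rm(}If $k=0$, then $n_2=n_1$ and $\cA\subset Q_\ell^{n_1}$.{\rm)}
\begin{enumerate}
\item The uniform probability of $\cA$ is at least $\exp(-\ell^{d-\sigma})$, and all the configurations in $\cA$ are regular.
\item If $k=1,2$, each $(X,Y)\in\cA$ satisfies \eqref{cheap} and has an optimal graph for $D^*$ with at most $\ell^{d-\sigma}$ defects. These graphs can be chosen so that the number of defects of each color in each cell of the $1$-grid is the same for all elements of $\cA$.
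\item If $k=0$, there is a measure $\nu$ of mass $n_1$ on $Q_\ell$ such that $W(X,\nu)\le(b+C\eta^{1/s})\ell^d$ for all $X\in\cA$.
\end{enumerate}
\end{lem}

\begin{proof}
A Poisson configuration violates (R1) with probability at most $\eta^2$. Given its cardinality $n\le2\ell^d$, it violates (R2) with probability at most $C\eta^2$, by Lemma \ref{fluct}(2). It violates (R3) or (R4) with probability smaller than any power of $1/L$. Hence, with probability at least $c\eta$, a Poisson sample is regular and satisfies \eqref{cheap}.

Consider such a sample and an optimal solution for $D^*$. A defect deeper than $\sqrt\ell$ costs at least $c\ell^{p/2}$ per unit mass. With (R4), this bounds the total mass of the defects by
\begin{equation}\label{defects}
C\ell^{d-\min(p,1)/2}\le C\ell^{d-4\sigma}.
\end{equation}
We now attach a label to the solution.

If $k=1,2$, the label consists of the two cardinalities and of the list of the colors and cells of the defects. By \eqref{defects} there are at most $\exp(C\ell^{d-4\sigma}\log\ell)$ labels.

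If $k=0$, let $\pi$ be the optimal plan and set $\nu_X=\pi_2+(X-\pi_1)$. This measure has the same mass as $X$. We have $W(X,\nu_X)\le(b+C\eta)\ell^d$, and $\|\nu_X-\1_{Q_\ell}\|$ is bounded by \eqref{defects}. The label consists of the cardinality of $X$ and of the integers $\lfloor\ell^p\nu_X(B)\rfloor$, where $B$ runs over the cells of a fixed $\ell^{1/(4s)}$-grid. This grid has at most $\ell^{d-2\sigma}$ cells, so there are at most $\exp(C\ell^{d-2\sigma}\log\ell)$ labels. If $X$ and $X'$ have the same label, we leave $\nu_X\wedge\nu_{X'}$ in place, transport as much as possible inside each cell, and move the rest arbitrarily. This gives
\begin{equation}\label{samelabel}
W(\nu_X,\nu_{X'})\le C\ell^{p/(4s)}\ell^{d-\min(p,1)/2}+C\ell^{d-2\sigma}\le C\ell^{d-2\sigma}.
\end{equation}

In each case, some label is realized on a set of samples of probability at least $c\eta\exp(-C\ell^{d-2\sigma}\log\ell)\ge2\exp(-\ell^{d-\sigma})$. This set is a projection of a Borel set, hence Lebesgue measurable. The label determines the cardinalities. Conditioning on them only increases the probability, and makes the points independent and uniform. We take for $\cA$ a compact subset with at least half of the measure. For $k=0$, we take $\nu=\nu_{X'}$ for one $X'\in\cA$, and (3) follows from \eqref{samelabel}.
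\end{proof}

Counting boundary conditions and then reflecting is also a known technique for maximal flows in first passage percolation, see \cite{kesten,rt}.

\subsection{Proof of Proposition \ref{screen}}
We paste elements of $\cA$ into a large configuration. We show that it is close to a uniform sample, and then that its cost is small.
\smallskip

\noindent{\bf Step 1.} {\it The tiling.}

Let $\bar n=(n_1+n_2)/2$ and $\rho=\bar n/\ell^d$. By (R1) and \eqref{scales}, $|\rho-1|\le C\eta$. Let $Q=Q_R$ be the cube of volume $N/\rho$, let $\lambda=\rho\1_Q$, and let $(X,Y)$ be a uniform $N$-sample in $Q$. By scaling, $a_N=\rho^{p/d-1}\EE F(X,Y)/|Q|$. It thus suffices to prove that
\begin{equation}\label{goal}
\EE F(X,Y)\le(b+C\eta^{1/s})|Q|.
\end{equation}

Let $m$ be the largest even integer with $(m+4)\ell\le R$. For $K$ large we have $m\ge\ell^{2p+2}$. Fix $h\in[\ell,3\ell]^d$ and set $P=h+Q_{m\ell}$. The faces of $P$ are at distance between $\ell$ and $5\ell$ from those of $Q$. We cut $P$ into the tiles $T_z=h+\ell z+Q_\ell$, $z\in\{0,\dots,m-1\}^d$.

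Let $\Phi_z:Q_\ell\to T_z$ be the isometry which replaces $x_i$ by $\ell-x_i$ whenever $z_i$ is odd, and then translates by $h+\ell z$. For adjacent tiles, $\Phi_{z'}\Phi_z^{-1}$ is the reflection in the common face. If $k=1,2$, we agree that $\Phi_z$ {\it also exchanges the colors} when $z_1+\dots+z_d$ is odd.

Let $n_z\in\{n_1,n_2\}$ be the number of red points in an element of $\Phi_z\cA$. Then $\sum_zn_z=m^d\bar n=\lambda(P)$, and the same holds for the blue points. The integer $N''=N-m^d\bar n=\lambda(Q\setminus P)$ satisfies
\begin{equation}\label{margin}
N''\le C|Q|/m.
\end{equation}
The images of the $r$-grid of $Q_\ell$ form an $r$-grid of $P$, which we extend to an $r$-grid of $Q$.
\smallskip

\noindent{\bf Step 2.} {\it The screened configuration.}

In each tile, take the first $n_z$ points of $X$ which fall there. If there are too few, complete them with new independent uniform points. Do the same for the blue points if $k=1,2$. The preimage of the resulting tuple under $\Phi_z$ is uniformly distributed. Replace it by an element of $\cA$ nearest for $d_H$, and send this element back to $T_z$. Finally, add a family $X''$ of $N''$ independent uniform points of $Q\setminus P$, independent of everything else. If $k=1,2$, the same family $X''$ is used for both colors.

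We obtain a red configuration $Z$ of $N$ points and, if $k=1,2$, a blue one $\tilde Z$. We claim that
\begin{equation}\label{close}
\EE W(X,Z)\le C\eta|Q|,\qquad\text{and}\qquad\EE W(Y,\tilde Z)\le C\eta|Q|\quad\text{if }k=1,2.
\end{equation}
The two proofs are identical. The variable $X(T_z)$ is binomial with mean $\bar n$, so (R1) gives $\EE|X(T_z)-n_z|\le C\eta^{-1}\ell^{d/2}$. By \eqref{blow} and Lemma \ref{freeze}(1), the replacement changes on average at most $C\ell^{d-\sigma/2}$ points per tile. With \eqref{margin} and \eqref{scales}, we find
\begin{equation}\label{hamming}
\EE\|X-Z\|\le CL^{-\sigma/2}|Q|.
\end{equation}
Next we write
$$Z^r-\lambda=\sum_z\Big(Z^r|_{T_z}-\frac{n_z}{\ell^d}\1_{T_z}\Big)+\sum_z\frac{n_z-\bar n}{\ell^d}\1_{T_z}+\big((X'')^r-\rho\1_{Q\setminus P}\big)$$
and estimate $[\cdot]_Q$ for each of the three terms. By (R2) and \eqref{paste}, the first contributes at most $\eta^{-2}r^{-\tau}|Q|$. For the second, group the tiles in adjacent pairs. On a pair the density takes two opposite values $\pm\vartheta$, with $\vartheta\le\eta^{-1}\ell^{-d/2}$. Moving the excess from one tile to the other gives a contribution at most $C\ell^p\vartheta^s|Q|\le C\eta^{-s}\ell^{-\tau}|Q|$. The third term and $X^r-\lambda$ are controlled by Lemma \ref{fluct}(2). Altogether,
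$$\EE[X^r-Z^r]_Q\le C\eta^{-1-s}r^{-\tau}|Q|.$$
We apply Lemma \ref{stab} with $\ep=\eta$. Together with Lemma \ref{fluct}(3) and \eqref{hamming}, it gives
$$\EE W(X,Z)\le C\big(\eta+r^pL^{-\sigma/2}+\eta^{-2s}r^{-\tau}\big)|Q|.$$
By \eqref{scales}, this proves \eqref{close}.
\smallskip

\noindent{\bf Step 3.} {\it Conclusion for $k=1,2$.}

In each tile we draw the image of the graph given by Lemma \ref{freeze}(2). We then remove the defects by adding edges. To each cell $B$ of the $1$-grid of $Q_\ell$ we assign a face of $Q_\ell$ nearest to its center, and we transport this assignment by the maps $\Phi_z$.

Suppose that the face assigned to $\Phi_zB$ is shared with a tile $T_{z'}$. Then $\Phi_{z'}B$ is the mirror image of $\Phi_zB$ and has the same assigned face. Since the colors are exchanged, the red defects of either cell are exactly as many as the blue defects of the other. We join them in pairs. A new edge has length at most $2d_{T_z}(v)+C$, where $v$ is its end in $T_z$, and likewise for its other end. We charge half of its cost to each end. By the definition of $D^*$ and the triangle inequality, the cost $c_1$ of all the edges drawn so far satisfies
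$$c_1^{1/s}\le\big(m^d(b+C\eta)\ell^d\big)^{1/s}+C\big(m^d\ell^{d-\sigma}\big)^{1/s}.$$

There remain the defects assigned to $\partial P$. If $d\ge2$, we group the tiles along each face of $P$ in adjacent pairs. The two tiles of a pair are mirror images with exchanged colors. Their defects assigned to this face can therefore be joined by edges of length at most $C\ell$, for a total cost $Cm^{d-1}\ell^{d+p}$. If $d=1$, the two extreme tiles are mirror images with exchanged colors, and we join their remaining defects at cost $C\ell(m\ell)^p$, with $p<1/2$. In both cases the additional cost is at most $C\ell^pm^{-1/2}|Q|\le C\eta|Q|$.

We finally join the two copies of each point of $X''$ by $k$ edges of length zero. The result is a $k$-regular graph on $(Z,\tilde Z)$ of cost at most $(b+C\eta^{1/s})|Q|$. If $k=1$, it is a perfect matching.

If $k=2$, each cycle is the cycle of a tile, or contains an added edge, or comes from $X''$. There are thus at most $Cm^d\ell^{d-\sigma}+N''$ cycles. By (R3), each cell of a $3\log^2\ell$-grid of $P$ contains a red point. Hence the red points of $P$ can be listed with steps at most $C\log^2\ell$. We insert each point of $X''$ in the list next to a nearest red point of $P$. This creates at most $2N''$ new steps, each of length at most $C\ell$. Lemma \ref{merge} then applies with
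$$J\le C\big(m^d\ell^{d-\sigma}+N''\big)\log^{2p}\ell+CN''\ell^p\le C\eta|Q|.$$

In both cases $F(Z,\tilde Z)\le(b+C\eta^{1/s})|Q|$, and \eqref{goal} follows from \eqref{lip} and \eqref{close}.
\smallskip

\noindent{\bf Step 4.} {\it Conclusion for $k=0$.}

There is no symmetry between colors now, and we use convexity instead. We make the dependence on $h$ explicit by writing $P_h$ for $P$, and we set $\nu_h=\sum_z(\Phi_z)_\#\nu$. By Lemma \ref{freeze}(3) and \eqref{close},
$$\EE W(X,\nu_h+X'')\le(b+C\eta^{1/s})|Q|.$$
The measure $\nu_h$ is deterministic and $X''$ is independent of $X$. By Jensen's inequality, we may replace $X''$ by its mean $\lambda-\rho\1_{P_h}$, and then average over $h\in[\ell,3\ell]^d$. Denoting this average by $\langle\cdot\rangle$, we obtain
\begin{equation}\label{averaged}
\EE W\big(X,\langle\nu_h\rangle+\lambda-\langle\rho\1_{P_h}\rangle\big)\le(b+C\eta^{1/s})|Q|.
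\end{equation}

Group the tiles in cubes of side $2\ell$. The measure $\nu_h$ is a sum of translates of one measure, carried by such a cube and symmetric with respect to its coordinate midplanes. Consequently
$$\langle\nu_h\rangle=\rho\,\omega*\1_B,\qquad B=[2\ell,(m+2)\ell]^d,$$
where $\omega$ is a probability measure on $[-\ell,\ell]^d$ which is invariant under each change of sign of a coordinate. The same holds for $\langle\rho\1_{P_h}\rangle$, with $\omega$ uniform. We claim that for any such $\omega$,
\begin{equation}\label{sym}
W(\omega*\1_B,\1_B)\le C\ell^p|B|/m.
\end{equation}
By convexity it suffices to treat the uniform measure on the points $(\pm a_1,\dots,\pm a_d)$. Write $B=E^d$. Then $\omega*\1_B$ is the product of the measures $\frac12(\1_{E+a_i}+\1_{E-a_i})$. Each of these is turned into $\1_E$ by folding back across the endpoints of $E$ the mass $|a_i|$ that lies outside. The product of the foldings moves a fraction at most $d/m$ of the mass, over a distance at most $C\ell$. This proves \eqref{sym}.

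Since $\lambda-\langle\rho\1_{P_h}\rangle\ge0$, the cost of transporting the second measure in \eqref{averaged} to $\lambda$ is at most $W(\langle\nu_h\rangle,\langle\rho\1_{P_h}\rangle)$. By \eqref{sym} this is at most $C\eta|Q|$. The triangle inequality gives \eqref{goal}, and the proposition holds with $\gamma=\gamma_0/s$. \qed

\section{Proof of Theorem \ref{th1}}\label{sec3}

By Propositions \ref{easy} and \ref{screen}, there is $\gamma\in(0,1)$ such that
$$|a_N-b(L)|+|a_N^{per}-b(L)|\le CL^{-\gamma}\qquad\text{for }L\ge L_0,\ N\ge L^K.$$
Hence $(a_N)$ is a Cauchy sequence. Its limit $\beta$ is positive because $a_N\ge c$. Letting $N\to\infty$ gives $|b(L)-\beta|\le CL^{-\gamma}$. Choosing $L=N^{1/K}$ then gives the bounds on $a_N$ and $a_N^{per}$, with exponent $\gamma/K$. Bounded values of $N$ and $L$ are covered by enlarging $C$. \qed

\section{The case of a general law}\label{sec4}

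In this section $L\ge1$ is fixed while $n\to\infty$. We partition $\RR^d$ into half-open cubes of side $Ln^{-1/d}$, and call $T_n(x)$ the one containing $x$. By the Lebesgue differentiation theorem, for Lebesgue almost every $x$,
\begin{equation}\label{leb}
n\,\big\|\mu|_{T_n(x)}-f(x)\1_{T_n(x)}\big\|\longrightarrow0.
\end{equation}
The localization follows the lines of \cite{bb,dss}. What is new is that, by Theorem \ref{th1}, the two bounds have the same constant.

\subsection{The lower bound}

\begin{prop}\label{lower}
For every probability measure $\mu$ and every open set $O$, almost surely $\liminf_ne_n(O)\ge\beta I(O)$.
\end{prop}

\begin{proof}
Let $E\subset O$ be compact and let $M>0$. For a cube $T$ of the partition, set $D_T=n^{p/d}D(X|_T,Y|_T;T)$, and define
$$S_n=\frac1n\sum_{T\cap E\neq\emptyset}\min(D_T,M).$$
For $n$ large, an edge $xy$ with $x$ in one of these cubes $T$ and $y\notin O$ satisfies $\frac12|x-y|^p\ge d_T(x)^p$. The argument for \eqref{super} therefore gives $e_n(O)\ge S_n$. Changing one sample point changes $S_n$ by at most $2M/n$. By McDiarmid's inequality and the Borel-Cantelli lemma, $S_n-\EE S_n\to0$ almost surely.

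Let $x$ satisfy \eqref{leb}, with $t=f(x)>0$. After dilation by $n^{1/d}$ and translation, the law of the sample points in $T_n(x)$ converges in total variation to that of a Poisson sample of intensity $t$ in $Q_L$. If $k=0$, the second measure converges as well, and we use the bound
$$|D(X,Y;Q_L)-D(X,Y';Q_L)|\le CL^p\|Y-Y'\|.$$
It is obtained by multiplying a plan by the density of $Y\wedge Y'$ with respect to $Y$. Hence $\EE\min(D_{T_n(x)},M)\to\EE\min(D^{(t)},M)$, where $D^{(t)}$ is the boundary functional of that Poisson sample. The cubes have volume $L^d/n$, so Fatou's lemma gives
$$\liminf_n\EE S_n\ge L^{-d}\int_{E\cap\{f>0\}}\EE\min\big(D^{(f(x))},M\big)\,dx.$$
By scaling, $\EE D^{(t)}=L^dt^{1-p/d}b(Lt^{1/d})$. Letting $M\to\infty$ along the integers, we find that almost surely
$$\liminf_ne_n(O)\ge\int_{E\cap\{f>0\}}f^{1-p/d}\,b(Lf^{1/d}).$$
We let $L\to\infty$ along the integers, using Theorem \ref{th1} and Fatou's lemma, and then let $E$ increase to $O$.
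\end{proof}

\subsection{The upper bound}
We need the following a priori estimate, proved in the appendix.

\begin{lem}\label{moment}
If $p<d/2$ and $q>dp/(d-p)$, then for every probability measure $\mu$,
$$\EE F_n(\mu)\le Cn^{1-p/d}\Big(\int|x|^q\,d\mu\Big)^{p/q}.$$
\end{lem}

We also recall that any finite subset of a cube of side $R$ can be listed so that
\begin{equation}\label{peano}
\sum_i|x_i-x_{i+1}|^d\le CR^d.
\end{equation}
Indeed, it suffices to follow a space-filling curve which is H\"older continuous of exponent $1/d$.

\begin{prop}\label{upper}
Under {\rm(H1)} or {\rm(H2)}, $\limsup_nn^{p/d-1}\EE F_n(\mu)\le\beta I(\RR^d)<\infty$.
\end{prop}

\begin{proof}
Constants may now depend on $\mu$. The finiteness of $I(\RR^d)$ is clear under (H2). Under (H1) it follows from Proposition \ref{lower}, Lemma \ref{moment} and Fatou's lemma.
\smallskip

\noindent{\bf Step 1.} {\it Stratification.}

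Consider finitely many disjoint sets $T$ of positive $\mu$-measure which together carry $\mu$. Set $\mu_T=\mu|_T/\mu(T)$ and $n_T=\lfloor n\mu(T)\rfloor$. Let $U_T$ consist of the first $n_T$ points of $X$ in $T$, completed if necessary by new independent points of law $\mu_T$. Let $X''$ consist of $n-\sum n_T$ new independent points, with law proportional to $n\mu-\sum n_T\mu_T$. Then $U=\sum U_T+X''$ is a family of $n$ independent points with mean $n\mu$, and
\begin{equation}\label{XU}
\EE\|X-U\|\le\sum_T\big(\sqrt{n\mu(T)}+2\big).
\end{equation}

If $k=1,2$, we build $V$ from $Y$ in the same way, with the same $X''$. If $k=0$, we set $V=\sum n_T\mu_T+X''$ and note that $\EE W(X,n\mu)\le\EE W(X,V)$ by Jensen's inequality. We solve the problem for $(U,V)$ separately in each $T$, join $X''$ to itself, and apply Lemma \ref{merge} if $k=2$. With \eqref{lip}, this gives
\begin{equation}\label{strat}
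\big(\EE F_n(\mu)\big)^{1/s}\le\Big(\sum_T\EE F_{n_T}(\mu_T)\Big)^{1/s}+4\big(\EE W(X,U)\big)^{1/s}+4(\EE J)^{1/s}.
\end{equation}
Here $J=0$ unless $k=2$. In that case the number of terms in $J$ is at most twice the number of sets $T$.
\smallskip

\noindent{\bf Step 2.} {\it The error terms for compactly supported $\mu$.}

We take for $T$ the cubes of side $Ln^{-1/d}$ charged by $\mu$. For $n$ large there are at most $CnL^{-d}$ of them, so \eqref{XU} gives $\EE\|X-U\|\le CnL^{-d/2}$. We claim that
\begin{equation}\label{errors}
\lim_{L\to\infty}\limsup_{n\to\infty}n^{p/d-1}\big(\EE W(X,U)+\EE J\big)=0.
\end{equation}

Under (H1), we dilate by $n^{1/d}$ and apply Lemma \ref{fluct}(1) with $r=L$. This gives $n^{p/d-1}\EE W(X,U)\le CL^{p-d/2}$. With the order \eqref{peano}, H\"older's inequality gives $J\le C(nL^{-d})^{1-p/d}$.

Under (H2), we send $\Omega$ to $Q_1$ by the bi-Lipschitz map, which changes all costs by bounded factors, and then dilate by $n^{1/d}$. The common mean of $X$ and $U$ now has a density bounded above and below on a cube of volume $n$. Lemmas \ref{stab} and \ref{fluct} give, for fixed $r\ge1$ and $\ep\le\ep_0$,
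$$n^{p/d-1}\EE W(X,U)\le C\big(\ep+r^pL^{-d/2}+\ep^{1-s}r^{-\tau}\big).$$
We let $L\to\infty$, then $r\to\infty$, then $\ep\to0$. Since $d\ge3$, Lemma \ref{fluct}(3) also holds with the exponent $2p$. For the order it provides, the Cauchy-Schwarz inequality gives $n^{p/d-1}\EE J\le CL^{-d/2}$. This proves \eqref{errors}.
\smallskip

\noindent{\bf Step 3.} {\it The main term for compactly supported $\mu$.}

We have $n^{p/d-1}\sum_T\EE F_{n_T}(\mu_T)=\int g_n$, where $g_n=L^{-d}n^{p/d}\,\EE F_{n_T}(\mu_T)$ on $T$ and $g_n=0$ elsewhere. Let $x$ satisfy \eqref{leb}. If $f(x)=0$, then $g_n(x)=0$ for $n$ large. Otherwise $n\mu(T_n(x))\to L^df(x)$, and the rescaled law $\mu_{T_n(x)}$ converges to the uniform law in total variation. Hence
$$\limsup_ng_n(x)\le g^L(x):=\max\big\{(j/L^d)^{1-p/d}a_j:\ j\ge1,\ L^df(x)-1\le j\le L^df(x)\big\},$$
with $\max\emptyset=0$.

The functions $g_n$ are supported in a fixed bounded set. Under (H2) they are bounded for fixed $L$. Under (H1), Lemma \ref{moment} applied to a translate of $\mu_T$ gives $g_n\le C(\mu(T)/|T|)^{1-p/d}$ on $T$, so they are bounded in $L^{d/(d-p)}$. In both cases they are uniformly integrable, and $\limsup_n\int g_n\le\int g^L$. By Theorem \ref{th1} and dominated convergence, $\int g^L\to\beta I(\RR^d)$ as $L\to\infty$. With \eqref{strat} and \eqref{errors}, this settles the case of compact support, which includes (H2).
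\smallskip

\noindent{\bf Step 4.} {\it Unbounded support.}

We apply \eqref{strat} to a large open ball $B$ and its complement, and set $t=\mu(B^c)$. Conditionally on the set in which each sample point falls, the points where $X$ and $U$ differ have bounded $p$-th moments. By \eqref{XU}, $\EE W(X,U)=O(\sqrt n)=o(n^{1-p/d})$. If we list $U_B$, $U_{B^c}$ and $X''$ one after the other, each by increasing index, then $\EE J=O(1)$. Step 3 applied to $\mu_B$ and Lemma \ref{moment} applied to $\mu_{B^c}$ yield
$$\limsup_nn^{p/d-1}\EE F_n(\mu)\le\beta I(B)+Ct^{1-p/d-p/q}\Big(\int_{B^c}|x|^q\,d\mu\Big)^{p/q}.$$
The exponent of $t$ is positive, and we let $B$ increase to $\RR^d$.
\end{proof}

\subsection{Proof of Theorem \ref{th2} and Corollary \ref{cor}}
Write $\xi_n=n^{p/d-1}F_n(\mu)=e_n(\RR^d)$ and $\xi=\beta I(\RR^d)$. Item (1) is Proposition \ref{lower} with $O=\RR^d$. Under (H1) or (H2), it implies $\EE(\xi-\xi_n)_+\to0$ by bounded convergence. Since $\EE|\xi_n-\xi|=\EE\xi_n-\xi+2\,\EE(\xi-\xi_n)_+$, item (2) follows from Proposition \ref{upper}.

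For item (3), let $A_n$ be the event that all the points of the $n$-sample have norm at most $n^{1/q}$. By the moment condition, almost surely $A_n$ holds for all large $n$. Conditionally on $A_n$ the points are independent, and changing one of them changes $F$ by at most $Cn^{p/q}$. For $k=0$ this uses H\"older's inequality: a probability measure $\nu\le n\mu$ satisfies $\int|y|^p\,d\nu\le Cn^{p/q}$. With $m_n=\EE(\xi_n\,|\,A_n)$, McDiarmid's inequality gives
$$\PP\big(|\xi_n-m_n|>\ep\ \big|\ A_n\big)\le2\exp\big(-c\ep^2n^{1-2p/d-2p/q}\big).$$
The exponent of $n$ is positive, so $\xi_n-m_n\to0$ almost surely. By item (2), $m_n\to\xi$, and item (3) follows.

Finally, apply Proposition \ref{lower} to all finite unions of open boxes with rational vertices. It follows that, almost surely, its conclusion holds for all open sets at once. By item (2), every subsequence has a further subsequence along which $e_n(\RR^d)\to\xi$ almost surely. Along it, the portmanteau theorem gives the weak convergence of $e_n$. This proves Corollary \ref{cor}. \qed

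\appendix

\section{Auxiliary estimates}

We first record that, for nonnegative measures of equal mass on a cube $Q$,
\begin{equation}\label{bbineq}
W(\nu,\nu')\le C\ep^{1-s}[\nu-\nu']_Q\qquad\text{if }\nu\ge\ep\1_Q.
\end{equation}
For $p\le1$ we have $W(\nu,\nu')=[\nu-\nu']_Q$. For $p>1$, let $j$ be admissible for $[\nu-\nu']_Q$. The curve $t^p\nu+(1-t^p)\nu'$, $t\in[0,1]$, solves the continuity equation with flux $pt^{p-1}j$, and its density is at least $\ep t^p$. The Benamou-Brenier formula \cite[Chap. 5]{sant} then gives $W(\nu,\nu')\le p^p\ep^{1-p}\int_Q|j|^p$.

\begin{proof}[Proof of Lemma \ref{fluct}]
(1) Let $\mathcal P_i$ be the partition obtained by grouping $2^i$ consecutive cells in each direction, the last group being possibly smaller. Let $\nu,\nu'$ have equal mass. We leave $\nu\wedge\nu'$ in place, then match as much mass as possible inside each element of $\mathcal P_0$, then of $\mathcal P_1$, and so on. This gives
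\begin{equation}\label{dyadic}
W(\nu,\nu')\le Cr^p\|\nu-\nu'\|+C\sum_i(2^ir)^p\sum_{B\in\mathcal P_i}|\nu(B)-\nu'(B)|,
\end{equation}
where only nontrivial partitions contribute. These have at most $C|Q|(2^ir)^{-d}$ elements. Since $\mathrm{Var}\,X(B)\le\lambda(B)$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{var}
\EE\sum_{B\in\mathcal P_i}|X(B)-\lambda(B)|\le C|Q|(2^ir)^{-d/2}.
\end{equation}
The same holds for $X'$, and the sum over $i$ converges because $p<d/2$.

(2) If $p\le1$, then $p<d/2$. We apply \eqref{dyadic} to $X^r$ and $\lambda^r$, and use \eqref{var}, whose case $i=0$ also bounds $\EE\|X^r-\lambda^r\|$.

If $p>1$, then $d\ge3$. Integrating $\nabla\varphi$ along the segments issued from $x\in Q$ gives
$$\varphi(x)-\frac1{|Q|}\int_Q\varphi=\int_Q\nabla\varphi\cdot g_x,\qquad|g_x(y)|\le C|x-y|^{1-d}.$$
Let $\bar g_x$ be the average of $g_{x'}$ over the points $x'$ of the cell of $x$. Then $|\bar g_x(y)|\le C(r+|x-y|)^{1-d}$, and the field $j=\sum_i(\bar g_{x_i}-\EE\bar g_{x_i})$ is admissible for $X^r-\lambda^r$. For $u=\max(p,2)$, Rosenthal's inequality gives
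\begin{align*}
\EE|j(y)|^u&\le C\Big(\int|\bar g_x(y)|^2\,d\lambda(x)\Big)^{u/2}+C\int|\bar g_x(y)|^u\,d\lambda(x)\\
&\le Cr^{u(1-d/2)}+Cr^{d+u(1-d)}\le Cr^{u(1-d/2)}.
\end{align*}
Hence $\EE|j(y)|^p\le Cr^{-\tau}$, and we integrate over $y\in Q$.

(3) Take a $1$-grid. We have $W(X,X^1)+W(\lambda,\lambda^1)\le C|Q|$, and $\EE W(\lambda^1,X^1)\le C|Q|$ by \eqref{bbineq} and (2). This proves the first assertion.

List the cells so that consecutive ones are adjacent, and cut $\lambda$, in this order, into $n=\lambda(Q)$ pieces of mass $1$. Each piece is carried by at most $\Lambda+2$ consecutive cells. Choose $z_i$ in the support of the $i$-th piece. The configuration $Z=(z_i)$ satisfies $W(Z,\lambda)\le Cn$, and the cyclic order $z_1,z_3,z_5,\dots,z_4,z_2$ has bounded steps. We transfer this order to $X$ through an optimal matching between $X$ and $Z$, whose expected cost is at most $C|Q|$.
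\end{proof}

\begin{proof}[Proof of Lemma \ref{stab}]
Let $A=(X-Z)_+$ and $B=(Z-X)_+$. Leaving the mass $(1-\ep)(X\wedge Z)$ in place, we get
$$W(X,Z)\le W\big(\ep X+(1-\ep)A,\ \ep Z+(1-\ep)B\big).$$
We use the triangle inequality with the intermediate measures $\ep\lambda+(1-\ep)A^r$ and $\ep\lambda+(1-\ep)B^r$. Their difference is $(1-\ep)(X^r-Z^r)$, so \eqref{bbineq} gives
$$W(X,Z)\le C_p\,\ep\big(W(X,\lambda)+W(Z,\lambda)\big)+Cr^p\|X-Z\|+C\ep^{1-s}[X^r-Z^r]_Q.$$
Finally $W(Z,\lambda)\le C_p\big(W(X,Z)+W(X,\lambda)\big)$, and the term containing $W(X,Z)$ is absorbed in the left-hand side for $\ep$ small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{merge}]
Orient the cycles, so that each red vertex has one outgoing edge. We examine the indices $i<n$ in two rounds, first the odd ones and then the even ones. If $x_i$ and $x_{i+1}$ currently lie on different cycles, we exchange the blue ends of their outgoing edges and put $i$ in $S$. This merges the two oriented cycles into one. At the end there is a single cycle, so $S$ has $M-1$ elements.

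An exchange modifies the lengths of two edges by at most $|x_i-x_{i+1}|$. Within one round, the exchanges concern distinct edges. Each round therefore increases $c(\cdot)^{1/s}$ by at most $(2J)^{1/s}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{moment}]
By scaling we may assume $\int|x|^q\,d\mu=1$. For $p<d/2$, Theorem 1 of \cite{fg} states that
$$\frac1n\,\EE W(X,n\mu)\le C\big(n^{-p/d}+n^{-(q-p)/q}\big),$$
apart from one exceptional value of $q$, which we avoid by lowering $q$ slightly. Since $(q-p)/q>p/d$, this proves the cases $k=0,1$.

For $k=2$, by \eqref{lip} it remains to bound $\EE F(X,X)$. Let $n_0$ be the number of points with $|x|\le1$, and $n_j$ the number with $2^{j-1}<|x|\le2^j$. We visit the nonempty shells in increasing order, using \eqref{peano} in each of them, and then close the cycle. By H\"older's inequality,
$$F(X,X)\le C\sum_{j\ge0}2^{jp}n_j^{1-p/d}.$$
By Jensen's inequality, $\EE n_j^{1-p/d}\le C(n2^{-jq})^{1-p/d}$. The series converges because $q(1-p/d)>p$.
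\end{proof}

\end{document}
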